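# Universal optima are finite in number on spheres and crystalline in Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Cohn and Kumar that for each $n\ge3$ there are only finitely many universally optimal configurations on $S^{n-1}$. We also prove that universal optimality forces crystallization in $\mathbb R^d$ for every $d$: outside a set of density zero, any universal optimum is locally close to one of finitely many periodic ones. Both results follow from rigidity theorems for point sets that are in equilibrium under every force law. Such sets cannot form fine nets in a curved manifold, and in Euclidean space every such net is periodic.

## 1. Introduction

### 1.1 Compact spaces

A finite set in $S^{n-1}$ is *universally optimal* if, among sets of the same size, it minimizes $\sum_{x\ne y}f(|x-y|^2)$ for every completely monotonic $f$. Cohn and Kumar [CK] introduced this notion and proved that many exceptional configurations have it. In the opposite direction they wrote [CK, §1]:

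> We conjecture that for each $n\ge3$ there are only finitely many universal optima in $\mathbb R^n$, but we cannot prove it even for $n=4$.

The case $n=3$ follows from a theorem of Leech [Le], which also underlies the classification in $\mathbb{RP}^2$ by Cohn and Woo [CW]. For $n\ge4$ there is numerical evidence [B+]. To our knowledge, however, only particular sizes $N$ had been excluded, such as $n+1<N<2n$ [CK] and, very recently, $(n,N)=(4,24)$ [CY].

**Theorem A.** *For every $n\ge3$ there are only finitely many universally optimal configurations on $S^{n-1}$, up to isometry. In every real, complex, quaternionic or octonionic projective space of real dimension at least $2$, the universal optima (as in [CK, §8]) have bounded size.*

The proof uses only steep potentials and no symmetry of the space.

**Theorem A′.** *Let $M$ be a closed connected Riemannian manifold of diameter $\Delta$ that is not flat. There is a number $N(M)$ with the following property. Let $\psi\in C^1((0,\Delta])$ satisfy $\psi'<0$ on $(0,\Delta)$. If a finite set $C\subset M$ minimizes $\sum_{x\neq y}e^{s\psi(\operatorname{dist}(x,y))}$ among sets of its size for arbitrarily large values of $s$, then $|C|\le N(M)$.*

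### 1.2 Euclidean space

We use the definitions of [CKMRV]. Write $B(z,R)$ for an open ball and $B_R=B(0,R)$. A locally finite set $C\subset\mathbb R^d$ has density $1$ if $|C\cap B_R|/\operatorname{vol}B_R\to1$. Its *lower $f$-energy* is
$$\liminf_{R\to\infty}\frac1{|C\cap B_R|}\sum_{x\ne y\in C\cap B_R}f(|x-y|^2).$$
It is a *ground state* for $f$ if this is a limit and no set of density $1$ has smaller lower energy. It is universally optimal if it is a ground state for all completely monotonic $f$.

Universal optima are known in dimension $1$ (Ventevogel and Nijboer; see [CKMRV]), in dimensions $8$ and $24$ [CKMRV], and in dimension $2$ [O]. Uniqueness among periodic sets is proved in [CKMRV] for $d=8,24$ and in [FP] for $d=2$. Each of these proofs starts from a known lattice. We know of no earlier result showing that a universal optimum in a general dimension must have any periodic structure.

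Fix an unbounded set $\mathcal I\subset(0,\infty)$. Call a set of density $1$ *$\mathcal I$-optimal* if it is a ground state for $f(t)=e^{-\alpha t}$ for every $\alpha\in\mathcal I$. Let $\mathcal U$ be the family of $\mathcal I$-optimal sets that are *periodic*, meaning finite unions of translates of a full-rank lattice. When $\mathcal I=(0,\infty)$, Bernstein's theorem shows that $\mathcal U$ is the family of periodic universal optima of density $1$ [CKMRV, §1.2].

Two sets *$\varepsilon$-match* in a ball if there is a bijection between subsets of them, containing all their points in that ball, which moves each point by less than $\varepsilon$.

**Theorem B.** *Let $d\ge1$.*

1. *The family $\mathcal U$ has only finitely many congruence classes. Each of its members is similar to a subset of an integral lattice.*
2. *Let $C$ be any $\mathcal I$-optimal set, and let $\varepsilon,L>0$. The set of $z\in\mathbb R^d$ for which $C$ $\varepsilon$-matches some member of $\mathcal U$ in $B(z,L)$ has asymptotic volume density $1$.*

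*In particular, if $\mathbb R^d$ contains a universal optimum, then it contains a periodic one.*

An exceptional set is unavoidable in part 2, because sparse modifications do not change the energy.

### 1.3 Balanced sets

Following [Le, CEKS], call $X\subset\mathbb R^d$ *balanced* if
$$\sum_{y\in X,\ |y-x|=r}(y-x)=0\qquad\text{for all }x\in X,\ r>0 .$$
In a closed manifold we replace $y-x$ by $\exp_x^{-1}y$ and consider only $r$ below the injectivity radius. A set is *$a$-separated* if distinct points are at least $a$ apart, and *$K$-dense* if every point of the space is within distance $K$ of it. A *Delone set* is a subset of $\mathbb R^d$ with both properties for some $a,K>0$.

**Theorem C.** *Let $M$ be a closed Riemannian manifold that is not flat, and let $K\ge1$. For all sufficiently small $\theta>0$, no balanced subset of $M$ is $\theta$-separated and $K\theta$-dense.*

**Theorem D.** *Every balanced Delone set in $\mathbb R^d$ is periodic and lies in a translate of a lattice. For given $d,a,K$ there are only finitely many such sets up to affine equivalence.*

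These resemble the theorems of Jordan and Bieberbach, but no group is given. Indeed, balanced spherical configurations can have trivial symmetry group [CEKS]. In the plane, Pierson and Wellman [PW] classified balanced sets under a minimal-distance hypothesis.

Our proofs use compactness and give no explicit value of $N(M)$. They also do not decide which Euclidean spaces contain a universal optimum.

### 1.4 Method

In a balanced set, suitable distances to a far point are repeated closer to the origin. This forces every infinitesimal deformation to grow at most polynomially. A Liouville argument then shows that the deformation is affine and cannot create curvature (§2). A blow-up argument, in the manner of Allard and Almgren [AA], turns this into exact local rigidity and proves Theorems C, A′ and A (§3). Unique continuation makes the rigidity global in $\mathbb R^d$ (§4), which gives periodicity (§5) and crystallization (§6).

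## 2. Infinitesimal rigidity

In this section $X\subset\mathbb R^d$ is $a$-separated and $K$-dense. A *shell system* on $X$ assigns to each $x\in X$ a partition of $X\setminus\{x\}$ into sets $S$, the *shells about $x$*, such that
$$|y-x|\text{ is constant for }y\in S,\qquad \sum_{y\in S}(y-x)=0. \tag{1}$$
Different shells may have the same radius. A shell system exists exactly when $X$ is balanced. We fix one, and write $\nabla_1$ for the gradient in the first of two vector variables.

**Lemma 1.** *For each $k\geq 0$ there is $L_k=L_k(d,K)$ such that every polynomial $P$ of degree at most $k$ satisfies*
$$\sup_{B(z,L_k)}|P|\le2\max_{X\cap B(z,L_k)}|P|\qquad(z\in\mathbb R^d).$$
*Consequently, if a smooth function $f$ vanishes on $X$, then $|f(z)|\le C\sup_{B(z,L_k)}|\nabla^{k+1}f|$ with $C=C(d,K,k)$.*

*Proof.* By equivalence of norms and scaling, $\sup|\nabla P|\le cL^{-1}\sup|P|$ on any ball of radius $L$, where $c=c(d,k)$. If $L>2K$, each point of the ball is within $3K$ of a point of $X$ in the ball. So any $L_k>\max(2K,6cK)$ works. For the second claim, apply the first to the Taylor polynomial of $f$ at $z$. ∎

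**Lemma 2.** *Let $u:X\to\mathbb R^m$ have at most polynomial growth, and let $b(x,y)$ be an $\mathbb R^m$-valued polynomial. Suppose that*
$$\sum_{y\in S}\big(u(y)-u(x)-b(x,y)\big)=0$$
*for every $x\in X$ and every shell $S$ about $x$. Then $u$ is the restriction of a polynomial.*

*Proof.* Choose an integer $\gamma\ge\max(0,\deg b)$ with $|u(x)|=O((1+|x|)^\gamma)$. Let $w\ge0$ be smooth and radial, supported in $1\le|v|\le4$ and equal to $1$ on $2\le|v|\le3$. For large $R$ put
$$U_R(z)=\frac{\sum_{y\in X}w\big(\frac{z-y}R\big)\big(u(y)-b(z,y)\big)}{\sum_{y\in X}w\big(\frac{z-y}R\big)} .$$
When $z\in X$, the weights are constant on the shells about $z$. Hence $U_R=u$ on $X$.

On $B_R$ the denominator is at least $cR^d$, and its $k$th derivatives are $O(R^{d-k})$. The $k$th derivatives of the numerator are $O(R^{d+\gamma-k})$. Thus $\nabla^{\gamma+1}U_R=O(1/R)$ on $B_R$.

Let $R\to\infty$ and use Taylor's theorem at $0$. On each finite $F\subset X$, the function $u$ is a limit of restrictions of polynomials of degree at most $\gamma$, so it is itself such a restriction. As $F$ increases to $X$, the interpolating polynomials form a decreasing sequence of nonempty finite-dimensional affine spaces. This sequence stabilizes. ∎

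**Lemma 3.** *Let $I(x,y)$ be a real polynomial with $I(x,x)=0$. Suppose that for every $x\in X$ and every shell $S$ about $x$,*
$$I(x,\cdot)\text{ is constant on }S,\qquad\sum_{y\in S}\nabla_1I(x,y)=0 .$$
*Then $I(z,z+v)$ does not depend on $z\in\mathbb R^d$.*

*Proof.* Let $D\geq 1$ bound the degree of $I$. Let $w\ge0$ be smooth and radial, supported in $B_2$ and equal to $1$ on $B_1$. For large $r$ put $R=r^{d+2D}$ and
$$\Phi(z)=\sum_{y\in X}w\Big(\frac{z-y}r\Big)I(z,y)^2 .$$
At a point $x\in X$, a shell $S$ contributes to $\nabla\Phi(x)$ a linear combination of $\sum_S(x-y)$ and $\sum_S\nabla_1I(x,y)$. The term $y=x$ contributes nothing. So $\nabla\Phi$ vanishes on $X$.

On $B_{2R}$ we have $\nabla^k\Phi=O(r^{d-k}R^{2D})$, which is $O(1/R)$ for a fixed large $k$. By Lemma 1, $\nabla\Phi=O(1/R)$ on $B_R$. Since $\Phi(0)=O(r^{d+2D})=O(R)$, it follows that $\Phi=O(R)$ on $B_R$.

Therefore $I(z,y)=O(R^{1/2})$ for $z\in B_R$ and $y\in X\cap B(z,L_D)$. By Lemma 1 the same bound holds for all $y\in B(z,L_D)$. So for fixed $|v|<L_D$, the polynomial $z\mapsto I(z,z+v)$ is $O(R^{1/2})$ on $B_R$ for all large $R$, and is constant. Being a polynomial identity, this extends to all $v$. ∎

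The next lemma says that a far point is pinned down by distances that already occur closer to the origin.

**Lemma 4.** *There are $R_0,C_0$ with the following property. For each $y\in X$ with $R=|y|\ge R_0$ there are $x_i,y_i\in X$, $1\le i\le d$, of norm at most $0.9R$, such that:*

- *$y$ and $y_i$ lie in the same shell about $x_i$;*
- *the matrix with rows $(y-x_i)/R$ has an inverse of norm at most $C_0$.*

*Proof.* Take an orthonormal basis $e_1,\dots,e_d$ with $y=Re_1$. Choose $x_i\in X$ within distance $K$ of $y/2-Re_i/10$. Then
$$(y-x_i)/R=e_1/2+e_i/10+O(1/R),$$
which gives the second property for large $R$.

Both $|x_i|$ and $|y-x_i|$ are at most $0.6R+K$. By (1), the shell about $x_i$ through $y$ contains a point $y_i$ with $\langle y_i-x_i,x_i\rangle\le0$. For large $R$,
$$|y_i|^2\le|x_i|^2+|y-x_i|^2\le2(0.6R+K)^2\le(0.9R)^2 .\qquad∎$$

A *curvature form* is a polynomial $q(x,y)$, homogeneous of degree $2$ in each of $x,y\in\mathbb R^d$, such that $q(x,y)=q(y,x)=q(x,y-x)$. In particular $q(x,x)=0$.

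**Proposition 5.** *Let $q$ be a curvature form and let $u:X\to\mathbb R^d$ be any function. Suppose that for every $x\in X$ and every shell $S$ about $x$,*
$$I(x,y):=2\langle x-y,u(x)-u(y)\rangle+q(x,y)\ \text{ is constant for }y\in S, \tag{2}$$
$$\sum_{y\in S}\big(2(u(x)-u(y))+\nabla_1q(x,y)\big)=0. \tag{3}$$
*Then $q=0$ and $u$ is affine.*

*Proof.* In the notation of Lemma 4, the equations $I(x_i,y)=I(x_i,y_i)$ form a linear system for $u(y)$. Solving it gives
$$|u(y)|\le C\Big(\max_{x\in X,\ |x|\le0.9|y|}|u(x)|+|y|^3\Big)\qquad(|y|\ge R_0).$$
Iterating $O(\log|y|)$ times shows that $u$ has polynomial growth. By (3) and Lemma 2, $u$ is a polynomial, and hence so is $I$. We have
$$\nabla_1I(x,y)=2(u(x)-u(y))+\nabla_1q(x,y)+2Du(x)^{T}(x-y),$$
which sums to zero on each shell by (1) and (3).

By Lemma 3, $I(x,x+v)$ is independent of $x$. Taking the terms of degree $2$ in $v$, we find that
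$$2\langle v,Du(x)v\rangle+q(x,v)\ \text{ is independent of }x. \tag{4}$$
Let $u_3$ be the cubic part of $u$. Then (4) gives $2\langle v,Du_3(x)v\rangle=-q(x,v)$. Setting $v=x$ gives $\langle x,u_3(x)\rangle=0$ for all $x$. The terms of bidegree $(2,2)$ in the identity $\langle x+v,u_3(x+v)\rangle=0$ now give
$$0=\langle v,Du_3(x)v\rangle+\langle x,Du_3(v)x\rangle=-\tfrac12\big(q(x,v)+q(v,x)\big).$$
Hence $q=0$.

By (4), $Du+Du^T$ is constant. So $\partial_i\partial_j\langle u,e_k\rangle$ is symmetric in $i,j$ and antisymmetric in $j,k$. It therefore vanishes, and $u$ is affine. ∎

## 3. Local rigidity and the finiteness conjecture

For fixed $a>0$, the $a$-separated subsets of $\mathbb R^d$ form a compact metrizable space under local convergence. Here $X_j\to X$ means:

- each $x\in X$ is a limit of points $x^j\in X_j$;
- for each $R$ and all large $j$, every point of $X_j\cap B_R$ equals $x^j$ for some $x\in X\cap B_{R+1}$.

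We keep the notation $x^j$.

**Proposition 6.** *Let $X_j\subset B_{R_j}$ be uniformly separated sets converging to a Delone set $X$, where $R_j\to\infty$ (we allow $R_j=\infty$). On $B_{R_j}\times B_{R_j}$ let*
$$D_j(x,y)=|x-y|^2+\kappa_jq_j(x,y),$$
*where $0\le\kappa_j\to0$ and $q_j$ converges in $C^1$ on compact sets to a curvature form $q$. Assume that $q\ne0$ or that all $\kappa_j$ vanish. Assume also that for any distinct $x,y\in X$ and all large $j$, the set*
$$S_j(x,y)=\{z\in X_j:D_j(x^j,z)=D_j(x^j,y^j)\}$$
*lies in a ball independent of $j$ and satisfies $\sum_{z\in S_j(x,y)}\nabla_1D_j(x^j,z)=0$.*

*Then $X$ is balanced. Along a subsequence, $\kappa_j=0$ and there are affine maps $A_j\to\mathrm{id}$ such that $A_jX$ is balanced and, for each $x\in X$, $x^j=A_jx$ for all large $j$.*

*Proof.* **Step 1: a limiting shell system.** Pass to a diagonal subsequence such that, for all $x,y,y'\in X$, the statement $D_j(x^j,y^j)=D_j(x^j,y'^j)$ is eventually true or eventually false. For each $x$ this partitions $X\setminus\{x\}$ into finite classes. For each class $S$ and all large $j$,
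$$D_j(x^j,y^j)\text{ is constant for }y\in S,\qquad\sum_{y\in S}\nabla_1D_j(x^j,y^j)=0. \tag{5}$$
Letting $j\to\infty$ gives (1). So the classes form a shell system, and $X$ is balanced.

**Step 2: subtracting the best affine solution.** Let $\mathcal Q$ be the linear space of symmetric matrices $Q$ for which $\langle Q(y-x),y-x\rangle$ is constant on every shell about every $x$. Let $\mathcal A$ be the set of invertible affine maps $x\mapsto Lx+b$ with $L^TL\in\mathcal Q$. For $A\in\mathcal A$, the images of the shells form a shell system on $AX$, so $AX$ is balanced.

The map $L\mapsto L^TL$ is a submersion from $GL_d(\mathbb R)$ to the symmetric matrices. Thus $\mathcal A$ is a submanifold of the space of affine maps, and its tangent space at the identity is
$$T=\{x\mapsto Bx+b:\ B+B^T\in\mathcal Q\}.$$

Let $F=X\cap B_{R_0}$, with $R_0$ as in Lemma 4 and so large that $F$ affinely spans $\mathbb R^d$. Restriction to $F$ embeds the affine maps linearly in the Euclidean space $(\mathbb R^d)^F$. For large $j$, let $A_j\in\mathcal A$ be a nearest point to $(x^j)_{x\in F}$. Then $A_j\to\mathrm{id}$. Put
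$$w_j(x)=x^j-A_jx,\qquad\varepsilon_j=\|w_j|_F\|+\kappa_j .$$
Then $w_j\to0$ pointwise, and $w_j|_F$ is orthogonal to $\mathcal A$ at $A_j$.

Since $A_j\in\mathcal A$, the equations (5) become
$$\langle c_j(x,y),w_j(x)-w_j(y)\rangle+\kappa_jq_j(x^j,y^j)\ \text{ is constant for }y\in S, \tag{6}$$
$$\sum_{y\in S}\big(2(w_j(x)-w_j(y))+\kappa_j\nabla_1q_j(x^j,y^j)\big)=0, \tag{7}$$
where $c_j(x,y)=2(A_jx-A_jy)+w_j(x)-w_j(y)\to2(x-y)$.

We claim that for each $y\in X$ there is $C_y$ with
$$|w_j(y)|\le C_y\varepsilon_j\quad\text{for all large }j. \tag{8}$$
This is clear for $y\in F$. For other $y$ we use induction on $|y|$. Applied to the $d$ triples $(x_i,y,y_i)$ of Lemma 4, equation (6) is a linear system for $w_j(y)$. Its matrix tends to an invertible matrix, and its right side is $O(\varepsilon_j)$ by induction. This proves (8).

**Step 3: blow-up.** Suppose $\varepsilon_j>0$ for infinitely many $j$. By (8), along a further subsequence $w_j/\varepsilon_j\to u$ pointwise on $X$ and $\kappa_j/\varepsilon_j\to\kappa$. Moreover
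$$\|u|_F\|+\kappa=1,\qquad u|_F\perp T .$$
Divide (6) and (7) by $\varepsilon_j$ and pass to the limit. Then $u$ satisfies (2) and (3) with the curvature form $\kappa q$.

By Proposition 5, $\kappa q=0$ and $u$ is affine. Either of our alternative assumptions now gives $\kappa=0$. Equation (2) then says that $u\in T$, so $u|_F=0$. This contradicts $\|u|_F\|+\kappa=1$.

Hence $\varepsilon_j=0$ for all large $j$, and (8) finishes the proof. ∎

**Proof of Theorem C.** Suppose there are such sets $C_j$ with $\theta_j\to0$. Choose $p\in M$ where the curvature tensor $\mathrm{Rm}$ is nonzero, and identify $T_pM$ with $\mathbb R^d$. Squared distance is smooth near $(p,p)$ and has the standard expansion
$$\operatorname{dist}(\exp_px,\exp_py)^2=|x-y|^2+q(x,y)+O\big((|x|+|y|)^5\big),\qquad q(x,y)=-\tfrac13\langle \mathrm{Rm}(x,y)y,x\rangle .$$
Here $q$ is a curvature form. It is nonzero because the sectional curvatures determine $\mathrm{Rm}$.

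Put $R_j=\theta_j^{-1/2}$ and
$$X_j=\{x\in B_{R_j}:\exp_p(\theta_jx)\in C_j\},\qquad D_j(x,y)=\theta_j^{-2}\operatorname{dist}(\exp_p\theta_jx,\exp_p\theta_jy)^2 .$$
The sets $X_j$ are $(1-o(1))$-separated, and a subsequence converges to a $1$-separated, $K$-dense set. By Taylor's theorem, $D_j$ has the form required in Proposition 6, with $\kappa_j=\theta_j^2$.

By the triangle inequality, $S_j(x,y)$ stays bounded. For large $j$ it corresponds to all the points of $C_j$ at one distance from $\exp_p(\theta_jx^j)$. The gradient of $\operatorname{dist}(\cdot,y)^2$ at $x$ is $-2\exp_x^{-1}y$, so balance of $C_j$ gives the last hypothesis of Proposition 6. That proposition yields $\theta_j^2=0$ along a subsequence, a contradiction. ∎

**Proof of Theorem A′.** Assume $|C|\ge2$, and let $\theta$ be the minimal distance in $C$.

First, $C$ is $\theta$-dense. Otherwise, move one point of a closest pair to a point at distance greater than $\theta$ from $C$. This reduces the number of pairs at distance $\theta$ and creates no shorter distance. So it lowers the energy for all large $s$.

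Second, $C$ is balanced, by the argument of [CEKS, §1]. Otherwise take $x\in C$ and the least $r$ below the injectivity radius for which
$$V=\sum_{y\in C,\ \operatorname{dist}(x,y)=r}\exp_x^{-1}y\ne0 .$$
Move $x$ with velocity $-V$. Points closer than $r$ contribute nothing to first order, and the distances to farther points are Lipschitz. As $s\to\infty$, the upper right derivative of the energy is therefore
$$2se^{s\psi(r)}\big(\psi'(r)|V|^2/r+o(1)\big).$$
This is negative for large $s$, contradicting minimality.

By Theorem C with $K=1$, $\theta$ is bounded below in terms of $M$ alone. Since $M$ is compact, $|C|$ is bounded. ∎

**Proof of Theorem A.** These spaces have positive curvature. Normalize the diameter to $\pi$. The potentials $e^{s\cos r}$, $s>0$, are completely monotonic functions of squared chordal distance. So Theorem A′ with $\psi=\cos$ bounds the size of a universal optimum.

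Two universal optima of the same size have equal energies for all $s$, and hence the same set of distances. On the sphere this leaves finitely many Gram matrices for each size. ∎

## 4. Global rigidity in Euclidean space

Let $\mathcal B(a,K)$ be the family of balanced, $a$-separated, $K$-dense subsets of $\mathbb R^d$. Proposition 6 with $\kappa_j=0$ shows that $\mathcal B(a,K)$ is compact and has the following property.

> **(LR)** If $X_j\to X$ in $\mathcal B(a,K)$, then along a subsequence there are affine maps $A_j\to\mathrm{id}$ such that $A_jX$ is balanced and, for each $R$, $X_j\cap B_R=A_jX\cap B_R$ for all large $j$.

We now upgrade this to $X_j=A_jX$. As in the theory of expansive directions [BL], the issue is to rule out two different sets that agree on a half-space.

**Lemma 7.** *There are $\rho>\delta>0$, depending only on $d,a,K$, with the following property. If $X,X'\in\mathcal B(a,K)$ agree in $B(z,\rho)$, then $(X\cup X')\cap B(z,3\rho)$ is $\delta$-separated.*

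*Proof.* Take $\rho=L_1$ from Lemma 1, so that the points of a $K$-dense Delone set in any ball of radius $\rho$ affinely span $\mathbb R^d$.

If no $\delta$ works, there are sequences $X_j\to Y$ and $X_j'\to Y'$ that agree in $B_\rho$, and distinct points $x_j\in X_j$, $x_j'\in X_j'$ with a common limit $y$. Apply (LR) to both sequences to get $A_j$ and $A_j'$.

Let $v\in Y\cap B_\rho=Y'\cap B_\rho$. For large $j$, both $A_jv$ and $A_j'v$ lie in $X_j$ and are close to $v$, so they coincide. Hence $A_j=A_j'$ for large $j$. But then $x_j=A_jy=A_j'y=x_j'$, a contradiction. ∎

The *hull* of a Delone set is the closure of its set of translates. The set is *repetitive* if its hull is minimal, that is, if every member of the hull has the same hull. By Zorn's lemma every hull contains a repetitive set. Affine maps preserve repetitivity.

The next lemma does not use balance. We put $\operatorname{dist}(x,\emptyset)=\infty$.

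**Lemma 8.** *Let $Y$ be a repetitive Delone set, $\nu$ a unit vector, and $H=\{x:\langle x,\nu\rangle\ge0\}$. Let $Z_+,Z_-\subset H$ be $a$-separated sets with $Z_-\subset Y$ and $0\in Z_+\cup Z_-$. Suppose that $Z_+\cap\partial H$ and $Z_-\cap\partial H$ are at distance at least $\delta>0$. Then $\operatorname{dist}(x,Z_+)\ne\operatorname{dist}(x,Z_-)$ for some $x\in Y\setminus H$.*

*Proof.* Suppose not. Let $Y$ be $K$-dense, let $\Omega$ be its hull, and write $\pi_E$ for orthogonal projection onto a linear subspace $E$.

Call $P\subset E$ *realizable* if, for every $\eta>0$, each finite subset of $P$ has a translate in the $\eta$-neighbourhood of $\pi_EY$ in $E$. This property passes to subsets, closures, translates, and projections onto subspaces of $E$. It also passes to limits: if the $P_j$ are realizable and every point of $P$ is the limit of a sequence $p_j\in P_j$, then $P$ is realizable.

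A *mirror in $E$* consists of a set $W\in\Omega$ and nonempty $a$-separated sets $V_\pm\subset E$ with $\operatorname{dist}(V_+,V_-)\ge\delta$, such that

- **(M1)** $\operatorname{dist}(p,V_+)=\operatorname{dist}(p,V_-)$ for all $p\in\pi_EW$;
- **(M2)** $\pi_EW\cup V_-$ is realizable.

**Descent.** Let $W\in\Omega$, let $e\in E$ be a unit vector, and let $V_\pm$ be $a$-separated subsets of $\{p\in E:\langle p,e\rangle\ge0\}$ with $0\in V_+\cup V_-$. Assume (M2), and assume (M1) for those $p$ with $\langle p,e\rangle<0$. Put $E'=E\cap e^\perp$ and $V'_\pm=V_\pm\cap E'$. Let $W'\in\Omega$ be a limit point of $W+te$ as $t\to+\infty$. We claim that both $V_\pm'$ are nonempty and that $(W',V'_\pm)$ satisfies (M1) and (M2) in $E'$.

Given $p'\in\pi_{E'}W'$, there are points $p_j-t_je\in\pi_EW$ with $p_j\in E'$, $p_j\to p'$ and $t_j\to\infty$. Since $V_\pm$ is locally finite,
$$\operatorname{dist}(p_j-t_je,V_\pm)^2-t_j^2=\inf_{v\in V_\pm}\big(|p_j-v|^2+2t_j\langle v,e\rangle\big)\longrightarrow\operatorname{dist}(p',V'_\pm)^2 .$$
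This proves (M1). One of the sets $V'_\pm$ contains $0$, so both are nonempty. Finally, $\pi_{E'}W'\cup V_-'$ lies in the closure of $\pi_{E'}(\pi_EW\cup V_-)$, which gives (M2).

Applying descent to $(Y,Z_\pm)$ in $\mathbb R^d$, with $e=\nu$, produces a mirror. Choose a mirror $(W,V_\pm)$ with $\dim E$ as small as possible, and put $P=\pi_EW$.

**The set $V_-$ is relatively dense in $E$.** Since $P$ is $K$-dense in $E$, (M1) shows that $\operatorname{dist}(\cdot,V_+)$ and $\operatorname{dist}(\cdot,V_-)$ differ by at most $2K$ on $E$. Suppose they are unbounded. Then there are open balls in $E$, with radii tending to infinity, that avoid $V_+\cup V_-$ and have points $z_j\in V_+\cup V_-$ on their boundaries.

Take a subsequential limit of $(W-z_j,V_\pm-z_j)$. Distance functions converge under local convergence, so the limit is again a mirror in $E$. Its two sets lie in a half-space whose boundary passes through $0$, and one of them contains $0$. Descent then gives a mirror of smaller dimension, which is impossible.

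**Counting.** Choose $R$ so that every open ball of radius $R$ in $E$ meets $V_-$. For $Q\subset E$, let $n(Q)$ be the largest number of points of $Q$ that lie in one open ball of radius $R$ and have pairwise distances greater than $\delta/4$. This number is finite, and its defining conditions are stable under small perturbations.

By (M2), $n(P\cup V_-)\le n(\pi_EY)$. By minimality of $\Omega$, the set $Y$ is a limit of translates of $W$, so $n(\pi_EY)\le n(P)$.

On the other hand, (M1) and $\operatorname{dist}(V_+,V_-)\ge\delta$ give $\operatorname{dist}(P,V_-)\ge\delta/2$. So a point of $V_-$ can be added to any set attaining $n(P)$. Hence $n(P\cup V_-)>n(P)$, a contradiction. ∎

**Proposition 9.** *If $X_j\to X$ in $\mathcal B(a,K)$, then along a subsequence $X_j=A_jX$ for affine maps $A_j\to\mathrm{id}$.*

*Proof.* First assume that $X$ is repetitive. Take $A_j$ from (LR). For large $j$, both $X_j$ and $A_jX$ lie in $\mathcal B(a/2,2K)$. Take $\rho,\delta$ from Lemma 7 for this family.

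Suppose that $X_j\ne A_jX$ along a subsequence. Let $z_j$ be a point of least norm in their symmetric difference. By (LR), $|z_j|\to\infty$. Passing to a subsequence, we may assume that
$$X_j-z_j\to Y_+,\qquad A_jX-z_j\to Y_-,\qquad z_j/|z_j|\to\nu .$$
The sets $Y_\pm$ are balanced and agree outside $H=\{x:\langle x,\nu\rangle\ge0\}$. The linear parts of the $A_j$ tend to the identity, so $Y_-=\lim(X-A_j^{-1}z_j)$. Thus $Y_-$ lies in the hull of $X$ and is repetitive.

Put $Z_+=Y_+\setminus Y_-$ and $Z_-=Y_-\setminus Y_+$. Apply Lemma 7 to the ball of radius $\rho$ inside $B_{|z_j|}$ that is tangent at $z_j$. It shows that $z_j$ is at distance at least $\delta$ from whichever of $X_j$ and $A_jX$ omits it. Hence $0\in Z_+\cup Z_-$. Applied to $Y_\pm$ and balls tangent to $\partial H$ from outside $H$, Lemma 7 shows that $Z_+\cap\partial H$ and $Z_-\cap\partial H$ are at distance at least $\delta$.

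Let $x\in Y_-\setminus H$, so that also $x\in Y_+$. Put $r=\operatorname{dist}(x,Z_+\cup Z_-)$. Subtracting the balance equations of $Y_+$ and $Y_-$ at radius $r$ about $x$ gives
$$\sum_{z\in Z_+,\ |z-x|=r}\langle z-x,\nu\rangle=\sum_{z\in Z_-,\ |z-x|=r}\langle z-x,\nu\rangle .$$
Every term is positive and at least one sum is nonempty, so both are nonempty. Thus $\operatorname{dist}(x,Z_+)=\operatorname{dist}(x,Z_-)$ for all $x\in Y_-\setminus H$. This contradicts Lemma 8, and proves the proposition for repetitive $X$.

Now let $X\in\mathcal B(a,K)$ be arbitrary. Some sequence of translates of $X$ converges to a repetitive set $X_*$. By the case just proved, $X$ is an affine image of $X_*$. So every $X\in\mathcal B(a,K)$ is repetitive. ∎

## 5. Proof of Theorem D

Finiteness up to affine equivalence follows from Proposition 9 and the compactness of $\mathcal B(a,K)$.

Fix $X\in\mathcal B(a,K)$, and take as shells about $x$ the nonempty sets $\{y\in X:|y-x|=r\}$, $r>0$. Let $\Gamma$ be the group of invertible affine maps that preserve $X$. It is discrete, since an element near the identity fixes the vertices of a simplex in $X$. Write $L(g)$ for the linear part of $g$, and $1$ for an identity matrix.

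**Step 1: many symmetries.** *For each $\varepsilon>0$ there is a finite $F\subset X$ such that every $x\in X$ can be written as $g_x(f_x)$, with $f_x\in F$, $g_x\in\Gamma$ and $\|L(g_x)-1\|<\varepsilon$.*

Otherwise there is a sequence $x_j\in X$ in which no term is the image of an earlier term under such an element of $\Gamma$. By Proposition 9, along a subsequence $X-x_j=A_jY$ with $0\in Y$ and $A_j\to\mathrm{id}$. By separation, $A_j0=0$ for large $j$. For large $j<k$, the map
$$x\mapsto x_k+A_kA_j^{-1}(x-x_j)$$
lies in $\Gamma$, sends $x_j$ to $x_k$, and has linear part near $1$. This is a contradiction.

**Step 2: these symmetries are unipotent.** We use the Zassenhaus lemma [R, Theorem 8.16]. It states that a Lie group has a neighbourhood $U$ of the identity such that, for every discrete subgroup $\Gamma$, the set $\Gamma\cap U$ lies in a connected nilpotent Lie subgroup.

Take such a $U$ in the affine group. Choose $\varepsilon<1/3$ so that $U$ contains all $g$ with $\|L(g)-1\|\le3\varepsilon$ and $|g(0)|\le\varepsilon$. Apply Step 1, taking $g_{x_0}=\mathrm{id}$ for one point $x_0\in F$. Put
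$$\Sigma=\{g_x^{-1}g_y:\ x,y\in X,\ |x-y|\le3K\}.$$
Each $\sigma=g_x^{-1}g_y\in\Sigma$ satisfies $\|L(\sigma)-1\|\le3\varepsilon$ and $|\sigma(f_y)-f_x|\le5K$. So $\Sigma$ is relatively compact, and hence finite. Any $x\in X$ is joined to $x_0$ by $O(1+|x|)$ steps in $X$ of length at most $3K$. Thus $g_x$ is a product of $O(1+|x|)$ elements of $\Sigma$.

Conjugation by a small dilation moves $\Sigma$ into $U$. Therefore $\Sigma$, and with it every $g_x$, lies in a connected nilpotent Lie subgroup $N$ of the affine group.

Let $N$ act linearly on $\mathbb R^{d+1}$, with $x$ identified with $(x,1)$, and let $\mathfrak n$ be its Lie algebra. The Fitting decomposition for nilpotent Lie algebras [J, Ch. II, §4] gives an invariant splitting $\mathbb R^{d+1}=V_0\oplus V_1$, where $\mathfrak n$ acts nilpotently on $V_0$ and $\mathfrak nV_1=V_1$. In particular $V_1\subset\mathbb R^d\times\{0\}$.

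The projection $\pi$ onto $V_1$ along $V_0$ commutes with $N$. So $\pi(x,1)=L(g_x)\pi(f_x,1)$ is bounded for $x\in X$. An affine function that is bounded on $X$ is constant. Hence $\pi$ vanishes on $\mathbb R^d\times\{0\}$, and $V_1=0$. By Engel's theorem, the matrices $\sigma-1$, $\sigma\in\Sigma$, are strictly triangular in a common basis. So any product of $d+1$ of them is zero.

**Step 3: only finitely many distances lie below any bound.** Write
$$(x,1)=\prod_i\big(1+(\sigma_i-1)\big)\,(f_x,1)$$
with $O(1+|x|)$ factors, and expand. This expresses $x$ as a sum of $O((1+|x|)^d)$ vectors from a fixed finite subset of $\mathbb R^d$. Let $b_1,\dots,b_m$ be a $\mathbb Z$-basis of the group generated by that subset. Then $x=\sum_ip_i(x)b_i$, where $p:X\to\mathbb Z^m$ has polynomial growth. (This is an address map in the sense of Lagarias [La].)

The $b_i$ are independent over $\mathbb Z$, so balance gives $\sum_{y\in S}(p(y)-p(x))=0$ for each shell $S$ about $x$. By Lemma 2, $p$ extends to a polynomial on $\mathbb R^d$.

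Let $c_1,\dots,c_\ell$ be a $\mathbb Z$-basis of the subgroup of $\mathbb R$ generated by the numbers $\langle b_i,b_{i'}\rangle$. There are symmetric integer matrices $Q_k$ such that, for $x,y\in X$,
$$|x-y|^2=\sum_kc_kI_k(x,y),\qquad I_k(x,y)=\big\langle Q_k(p(x)-p(y)),\,p(x)-p(y)\big\rangle\in\mathbb Z .$$
By independence of the $c_k$, each $I_k(x,\cdot)$ is constant on the shells about $x$. Also $\nabla_1I_k=2Dp(x)^TQ_k(p(x)-p(y))$ sums to zero on each shell.

By Lemma 3, $I_k$ is a polynomial in $x-y$. So the integers $I_k(x,y)$ are bounded when $|x-y|$ is bounded. This proves Step 3.

**Step 4: periodicity.** Fix a nondegenerate simplex with vertices in $X$. By Step 3, any $g\in\Gamma$ with $L(g)$ close enough to $1$ preserves its edge lengths, and is therefore an isometry. By Step 1, the isometry group of $X$ has finitely many orbits on $X$. It is thus a discrete cocompact group of isometries of $\mathbb R^d$. By Bieberbach's first theorem it contains a full-rank lattice $\Lambda$ of translations. So $X$ is periodic.

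**Step 5: rationality.** Let $u:\mathbb R^d\to\mathbb Q$ be any $\mathbb Q$-linear map that vanishes on $\Lambda$. It takes finitely many values on $X$. The balance equations at a point where $u|_X$ is maximal show that $u$ is constant on $X$. Hence $X-X\subset\mathbb Q\Lambda$. Since $X/\Lambda$ is finite, $X-X\subset\frac1k\Lambda$ for some integer $k\geq1$. ∎

## 6. Proof of Theorem B

We may assume that an $\mathcal I$-optimal set $C$ exists. For $\alpha\in\mathcal I$, let $e(\alpha)<\infty$ be its energy. Let $a$ be the supremum of all $r$ for which some $r$-separated set has density $1$. We need two facts.

**(i)** *Every $a$-separated set has upper density at most $1$.* Otherwise, by averaging, for some $\eta>0$ there are cubes of arbitrarily large side $T$ that contain at least $(1+\eta)T^d$ of its points. Repeat such a cube with period $T+a$ and dilate to density $1$. For large $T$ this contradicts the definition of $a$.

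**(ii)** *For each $r<a$, $e(\alpha)=O(e^{-\alpha r^2})$ as $\alpha\to\infty$.* This follows by comparison with an $r$-separated set of density $1$.

### A stationary limit

Let $P_R$ be the law of $C-z$, with $z$ uniform in $B_R$. We regard it as a probability measure on the space of locally finite multisets, with the vague topology. The number of points in a fixed ball has bounded second moment under $P_R$ as $R\to\infty$, because $e(\alpha)$ is finite. So the $P_R$ are tight, and every limit point $P$ is translation invariant with intensity $1$.

Fix such a $P$. Let $\varphi\ge0$ be continuous and compactly supported, with integral $1$. For $\alpha\in\mathcal I$,
$$\mathbb E_P\sum_{x\ne y}\varphi(x)e^{-\alpha|x-y|^2}\le e(\alpha), \tag{9}$$
where the sum is over ordered pairs of distinct particles. To see this, insert a continuous compactly supported cutoff $\chi(x-y)$ with $0\le\chi\le1$. The sum becomes a continuous nonnegative function whose $P_R$-mean is at most $e(\alpha)+o(1)$. Pass to the limit, and then let $\chi\uparrow1$.

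By (9), $\mathbb E_P\sum_{x\neq y,\,|x-y|\le r}\varphi(x)\le e^{\alpha r^2}e(\alpha)$. For $r<a$ this tends to $0$ as $\alpha\to\infty$, by (ii). So the $P$-random configuration $X$ is almost surely an $a$-separated set.

For bounded measurable $h$, Wiener's pointwise ergodic theorem for balls [W] shows that
$$\langle h\rangle=\lim_{R\to\infty}\frac1{\operatorname{vol}B_R}\sum_{x\in X\cap B_R}h(X-x)$$
exists almost surely, and that $\mathbb E_P\langle h\rangle=\mathbb E_P\sum_x\varphi(x)h(X-x)$.

### The limit is a crystal

Fix a countable unbounded set $\mathcal I_0\subset\mathcal I$. The following statements hold almost surely.

*$X$ has density $1$.* Its density has mean $1$ and is at most $1$ by (i).

*$X$ has energy $e(\alpha)$ for all $\alpha\in\mathcal I_0$.* Since $X$ is separated, boundary terms are negligible, and its energy is $\langle h\rangle$ for $h(X)=\sum_{y\in X\setminus\{0\}}e^{-\alpha|y|^2}$. This is at least $e(\alpha)$ by optimality of $C$, and its mean is at most $e(\alpha)$ by (9).

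*$X$ is $a$-dense.* Otherwise, by invariance and the ergodic theorem, the open set $\{z:\operatorname{dist}(z,X)>a\}$ has positive density with positive probability. Adding a maximal $a$-separated subset of it to $X$ contradicts (i).

*$X$ is balanced.* For $\alpha\in\mathcal I_0$ put
$$G(x)=\sum_{y\in X}(x-y)e^{-\alpha|x-y|^2},$$
which is bounded on $X$. For small $t>0$, the set $\{x+tG(x):x\in X\}$ has density $1$. By Taylor's theorem its lower energy is
$$e(\alpha)-4\alpha t\,\langle|G|^2\rangle+O(t^2).$$
Optimality forces $\langle|G|^2\rangle=0$. Taking expectations and using invariance, we get $G(x)=0$ for all $x\in X$, almost surely. If some sphere about $x$ were unbalanced, the smallest such sphere would dominate $G(x)$ as $\alpha\to\infty$ in $\mathcal I_0$. So none is.

Thus $X\in\mathcal B(a,a)$ almost surely, and $X$ is periodic by Theorem D.

The Gaussian energy of a periodic set is a series $\sum_rm(r)e^{-\alpha r^2}$ with $m(r)>0$, where $r$ runs over its locally finite set of distances. Letting $\alpha\to\infty$ shows that the values on $\mathcal I_0$ determine the series term by term. So almost all $X$ have the same energy for every $\alpha$. By (9), this energy is at most $e(\alpha)$ for each $\alpha\in\mathcal I$. We conclude that
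$$X\in\mathcal U\cap\mathcal B(a,a)\quad P\text{-almost surely}. \tag{10}$$

### Proof of part 2

The configurations that $\varepsilon$-match some member of $\mathcal U$ in $B_L$ contain an open neighbourhood $O$ of $\mathcal U$. By (10), every limit point of the tight family $(P_R)$ gives $O$ measure $1$. Hence $P_R(O)\to1$. Since $\mathcal U$ is translation invariant, this is the assertion.

### Proof of part 1

If $C\in\mathcal U$, then $P$ is carried by the compact set of translates of $C$. So (10) gives $\mathcal U\subset\mathcal B(a,a)$. As above, all members of $\mathcal U$ have the same locally finite set of distances.

Suppose that $X_j\in\mathcal U$ are pairwise noncongruent. By compactness and Proposition 9, along a subsequence $X_j=A_jX$ with $A_j\to\mathrm{id}$. Fix a nondegenerate simplex in $X$. The edge lengths of its images under $A_j$ lie in a locally finite set and converge to its own edge lengths, so they eventually equal them. Then $A_j$ is an isometry for all large $j$, a contradiction.

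Finally, let $X\in\mathcal U$. By Theorem D, $X-X\subset J\mathbb Z^d$ for some invertible matrix $J$. For traceless symmetric $B$, the set $e^{tB}X$ has density $1$, so its energy is stationary at $t=0$ for each $\alpha\in\mathcal I$. Letting $\alpha\to\infty$ gives $\sum_v\langle Bv,v\rangle=0$, where $v=x-y$ runs over the closest pairs of $X$ modulo periods.

Hence $\sum_vvv^T=c\cdot1$ with $c>0$. Writing $v=Jk_v$ with $k_v\in\mathbb Z^d$, we obtain
$$J^TJ=c\Big(\sum_vk_vk_v^T\Big)^{-1}.$$
The Gram matrix of $J\mathbb Z^d$ is therefore a multiple of a rational matrix, so this lattice is similar to an integral lattice. ∎
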